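\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Fbar}{\overline{F}}
\newcommand{\Fqbar}{\overline{F}_{\mathfrak q}}

\title{Linear independence of points on Shimura curves over totally real fields}
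\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a compact Shimura curve over a totally real field $F$, with geometric components of genus $g$, and let $\fq$ be a prime of $F$ dividing neither the discriminant nor the level. We show that every Galois-stable set of at most $cg/\log g$ algebraic points of $M$ is linearly independent in the Jacobian, and that so is every set of at most $cg$ points unramified at $\fq$. The constant $c>0$ is explicit and depends only on the norm of $\fq$, and the second bound has the best possible order of magnitude. The $\fq$-adic logarithms of the points are independent as well.

The result applies to CM points with arbitrary CM fields and conductors prime to $\fq$. It also gives, for every character of the field of definition of a CM point of small degree, a Hilbert modular form on $M$ whose twisted $L$-function has a simple central zero. The proof uses the congruence relation and a bound for the gonality of the special fibre. It needs no estimates for heights or $L$-functions.
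\end{abstract}

\maketitle

\section{Introduction}
Let $F$ be a totally real field and $B$ a quaternion division algebra over $F$ that is split at exactly one real place. To each open compact subgroup $U$ of $\widehat B^\times$ is attached a Shimura curve $M_U$ over $F$, with Jacobian $J_U$. Subtracting from a point the Hodge class of its component, normalized to have degree $1$, gives a map
$$\iota\colon M_U(\Fbar)\longrightarrow J_U(\Fbar)\otimes\Q .$$
The images of CM points are the main known source of points on $J_U$ and its quotients, and one would like to know which linear relations they satisfy.

This has mostly been studied on a fixed curve. Nekov\'a\v{r} and Schappacher \cite{NS} proved that only finitely many Heegner points become torsion on a given elliptic quotient of a modular curve, and Khare and Rajan \cite{KR} treated Shimura curves over $\Q$. Independence of several points on an elliptic quotient was studied by Rosen and Silverman \cite{RS}, Buium and Poonen \cite{BP}, Templier \cite{Templier}, and Pila and Tsimerman \cite{PT}. In these works the discriminants are large in terms of the curve. When instead the level grows, one can estimate heights, as Michel and Ullmo \cite{MU} did for Heegner points on $X_0(N)$. For definite quaternion algebras, where central values take the place of heights, there are the exact averages of Feigon and Whitehouse \cite{FW}.

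Here we let $F$, $B$ and $U$ vary freely, and we do not assume that the points are CM points. Let $2\pi\kappa$ be the hyperbolic area of a connected component of $M_U(\C)$. If $g$ is the genus of this component, then $\kappa\geq 2g-2$. Call a prime $\fq$ of $F$ \emph{good} if $B$ is split at $\fq$ and $U=\GL_2(\OO_\fq)\times U^\fq$. We prove the following.

\begin{theorem}\label{main}
Let $\fq$ be a good prime, of norm $q$, residue characteristic $\ell$ and ramification index $e_0$ over $\Q$. Fix a place of $\Fbar$ above $\fq$. Let $P_1,\dots,P_k\in M_U(\Fbar)$ be distinct, and let $e_i$ be the ramification index of $F(P_i)/\Q$ at this place. Suppose that one of the following holds:
\begin{itemize}
\item[a)] $\displaystyle\sum_{i=1}^k e_i\log_2(3qe_i)\leq \frac{\kappa}{40q^2}$;
\item[b)] the set $\{P_1,\dots,P_k\}$ is $\Gal(\Fbar/F)$-stable and $\displaystyle ke_0\log_2(5qe_0k)\leq\frac{\kappa}{40q^2}$.
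\end{itemize}
Then $\iota(P_1),\dots,\iota(P_k)$ are linearly independent over $\Q$. Moreover, their logarithms at the chosen place are linearly independent over $\Q_\ell$.
\end{theorem}

A lower bound for the gonality of $M_U$ by itself excludes only those relations $\sum c_i\iota(P_i)=0$ that come from a principal divisor of small degree. In Theorem~\ref{main} only the number of points is restricted. The coefficients $c_i$, and the order of the torsion point that the relation produces, are arbitrary. For unramified points and fixed $q$, the number of points allowed is proportional to the genus, which cannot be improved; see Remark~\ref{sharp}.

For Eichler levels the statement takes a simple form.

\begin{corollary}\label{eichler}
Let $U=\widehat{\OO}^\times$ for an Eichler order $\OO\subset B$ whose reduced discriminant has norm $N$, and let $\varepsilon>0$. If $N$ is large enough in terms of $F$ and $\varepsilon$, then the points of any $\Gal(\Fbar/F)$-stable subset of $M_U(\Fbar)$ with at most $N^{1-\varepsilon}$ elements have linearly independent images in $J_U(\Fbar)\otimes\Q$.
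\end{corollary}

One may expect independence for \emph{any} $cg$ points, with $c$ depending only on $q$. We fall short of this. Theorem~\ref{main} says nothing about points that have large degree and are also highly ramified at every place above every small good prime.

The congruence relation was combined with gonality bounds, in order to rule out points of low degree on $X_1(N)$, by Derickx, Kamienny, Stein and Stoll \cite[Proposition 7.1]{DKSS} and by Derickx and Najman \cite[Proposition 4.3]{DN}. We use a form of their operator $T_q-q\langle q\rangle-1$ that contains a Frobenius element, so that it applies to divisors over any field. Operators of this shape, applied to $p$-adic logarithms, also underlie the local results of Buium and Poonen \cite{BP}. In \cite{DKSS,DN} the gonality is compared with the degree of a divisor. We compare the gonality of the special fibre with the size of its support. The device for this is Lemma~\ref{powersums}, an estimate that does not depend on the coefficients. It is applied in the manner of the Chabauty--Coleman method for symmetric powers \cite{Siksek}.

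\subsection{Overview}
Suppose that a non-zero divisor $R=\sum c_iP_i$ has logarithm zero. The congruence relation provides an operator $A$ such that $AR$ still has logarithm zero, and has degree zero on every residue disc. We reach a contradiction from three facts.
\begin{itemize}
\item The divisor $AR$ is not zero (Proposition~\ref{kernel}).
\item The components of the special fibre have gonality at least $\kappa/(5q)$ (Proposition~\ref{gonality}).
\item A non-zero divisor of degree zero on every residue disc has non-zero logarithm, provided its support is small compared with this gonality (Proposition~\ref{tiny}).
\end{itemize}
Theorem~\ref{main} and Corollary~\ref{eichler} are proved in Section~\ref{sec:proof}. Section~\ref{sec:CM} contains the applications to CM points and to central derivatives.

\section{Conventions and notation}
By the \emph{gonality} $\gon Y$ of a smooth projective connected curve $Y$ over an algebraically closed field we mean the least degree of a non-constant map $Y\to\PP^1$.

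We fix a good prime $\fq$, with $q$, $\ell$ and $e_0$ as in Theorem~\ref{main}, and a uniformizer $\varpi$ of $\OO_\fq$. The valuation $v$ on $\Fqbar$ is normalized by $v(\ell)=1$. We embed $F$ in $\R$ by the real place at which $B$ splits, and take $\Fbar\subset\C$. The chosen place is induced by an $F$-embedding $\Fbar\to\Fqbar$, which we extend to an isomorphism of fields $\C\simeq\Fqbar$. In this way we identify $M_U(\C)$ with $M_U(\Fqbar)$. For a point $P$ we write $e(P)$ for the ramification index of $F_\fq(P)/\Q_\ell$. Finally, $\varphi\in\Gal(\Fqbar/F_\fq)$ is a fixed element that induces $x\mapsto x^q$ on the residue field.

\subsection{Shimura curves}
We use the canonical models of \cite[Chapter 3]{YZZ}. The curve $M_U$ is smooth, projective and connected over $F$, and
$$M_U(\C)=B^\times\backslash(\C\smallsetminus\R)\times\widehat B^\times/U .$$
We write $[z,b]$ for the class of $(z,b)$. A \emph{component} always means a geometric connected component. Each one has the form $X=\Gamma\backslash\HH$ for a cocompact Fuchsian group $\Gamma$. Its \emph{Hodge class} is
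$$\xi_X=K_X+\sum_{P\in X}\Bigl(1-\frac1{r_P}\Bigr)P\ \in\ \Pic(X)\otimes\Q,$$
where $r_P$ is the ramification index of $\HH\to X$ above $P$. Hodge classes are compatible with pull-back under change of level and with the Galois action. They all have the same degree $\kappa>0$, since the components are Galois conjugate. For $P\in X$ we put $\iota(P)=[P]-\kappa^{-1}\xi_X$, and we extend $\iota$ linearly to divisors.

\subsection{Hecke operators}
Write $\GL_2(\OO_\fq)\diag(\varpi,1)\GL_2(\OO_\fq)=\coprod_{i=0}^q\alpha_i\GL_2(\OO_\fq)$, and define
$$T_0[z,b]=\sum_{i=0}^q[z,b\alpha_i],\qquad S_0[z,b]=[z,b\varpi].$$
The correspondence $T_0$ is given by two maps $M_{U_0(\fq)}\to M_U$ of degree $q+1$, where $U_0(\fq)\subset U$ has Iwahori level at $\fq$. The map $S_0$ is an automorphism of finite order. Both are defined over $F$, and they commute with each other and with push-forward under a change of $U^\fq$. Since the $\alpha_i$ have the same determinant up to units, $T_0$ sends each component to a single component.

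\subsection{Logarithms}\label{sec:log}
The logarithm $\log\colon J_U(\Fqbar)\to\Lie(J_U)\otimes_F\Fqbar$ is a homomorphism that commutes with $\Gal(\Fqbar/F_\fq)$ and with endomorphisms of $J_U$. We extend it $\Q_\ell$-linearly. If a divisor $D$ has degree zero on each component and $\omega$ is a regular differential, we write $\int_D\omega$ for the value of $\log[D]$ on $\omega$. When $P$ and $Q$ lie in the same residue disc of a smooth model, $\int_{P-Q}\omega$ is obtained by expanding $\omega$ in a parameter on that disc and integrating term by term; see \cite{Coleman}.

\section{Previous results}
We need the good reduction of Shimura curves and the congruence relation. Let $\Phi$ denote the $q$-power Frobenius endomorphism of a curve over $\F_q$, and $\Phi^t$ the transposed correspondence.

\begin{theorem}[Shimura, Morita, Carayol]\label{carayol}
If $U^\fq$ is sufficiently small, then $M_U$ has a smooth projective model $\mathcal M_U$ over $\OO_\fq$ to which $S_0$ extends. There are integers $a,a'$ such that the cycle $T_0$ on $M_U\times M_U$ specializes to $S_0^a\Phi+S_0^{a'}\Phi^t$.
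\end{theorem}

See \cite{Morita} and \cite[Sections 6 and 10]{Carayol}, and also \cite{Buzzard} for $F=\Q$. The values of $a$ and $a'$ depend only on the sign conventions for the canonical model and will not matter. We put
$$T=S_0^{-a}T_0,\qquad S=S_0^{a'-a}.$$

Call $U$ \emph{small} if Theorem~\ref{carayol} applies to it and the groups $\Gamma$ act freely on $\HH$. In that case the two maps defining $T$ are \'etale, $\xi_X=K_X$, and the components have genus at least $2$. Every $U$ has a small open normal subgroup $U'=\GL_2(\OO_\fq)\times U'^{\fq}$. To pass from $U'$ back to $U$ we use the following result.

\begin{theorem}[{Katz--Mazur, \cite[Notes on Chapters 8 and 10]{KM}}]\label{quotient}
The quotient of a smooth projective relative curve over a discrete valuation ring $\OO$ by a finite group of $\OO$-automorphisms is smooth over $\OO$.
\end{theorem}

The next theorem is used only for Corollary~\ref{derivative}. It follows from the extension of the Gross--Zagier formula \cite{GZ} to Shimura curves.

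\begin{theorem}[Yuan--Zhang--Zhang]\label{yzz}
Let $P\in M_U(\Fbar)$ have CM by a quadratic extension $K/F$, and let $\chi$ be a complex character of the abelian group $\Gal(K(P)/K)$. Suppose that
$$\sum_{\sigma\in\Gal(K(P)/K)}\chi(\sigma)\,\iota(\sigma P)\neq0\quad\text{in }J_U(\Fbar)\otimes\C .$$
Then there is a cuspidal automorphic representation $\pi$ of $\GL_2$ over $F$, of parallel weight $2$ and occurring in $J_U$, such that $L(s,\pi,\chi)$ has a simple zero at the centre.
\end{theorem}
\begin{proof}
The sum has non-zero projection to the $\pi$-isotypic part of $J_U(\Fbar)\otimes\C$ for some $\pi$, and this projection has non-zero N\'eron--Tate height. By \cite[Theorem 1.2]{YZZ}, the height is a multiple of $L'(1/2,\pi,\chi)$ by a sum of products of local toric integrals. So $L'(1/2,\pi,\chi)\neq0$, and the local integrals do not vanish identically. By the theorem of Tunnell and Saito \cite[Theorem 1.3]{YZZ}, the latter forces the global root number to be $-1$.
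\end{proof}

\section{Auxiliary results}
From now on $U$ is arbitrary. Fix a small open normal subgroup $U'$ as above, let $G=U/U'$, and let $\rho\colon M_{U'}\to M_U=M_{U'}/G$ be the quotient map. The action of $G$ commutes with $T$, $S$ and $\varphi$. It extends to $\mathcal M_{U'}$, because smooth models are unique in genus at least $2$. By Theorem~\ref{quotient}, $\mathcal M_U:=\mathcal M_{U'}/G$ is a smooth projective model of $M_U$.

We denote reduction by a bar. The map $X\mapsto\overline X$ is a bijection between the components of the generic and of the special fibre. Pushing forward from level $U'$, we find for every point $P$ of $M_U$ that
\begin{equation}\label{congruence}
\overline{TP}=(\Phi\overline P)+q\,(S\Phi^{-1}\overline P),\qquad \overline{\varphi P}=\Phi\overline P .
\end{equation}

At level $U'$ the correspondence $T$ is \'etale, so it sends the canonical class of a component to $q+1$ times the canonical class of the image component. Pushing forward by $\rho$, which has the same degree on all components, gives the corresponding statement for Hodge classes at level $U$. Hence
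\begin{equation}\label{equivariance}
\iota\ \text{ commutes with }\ T,\ S\ \text{ and }\ \varphi .
\end{equation}

Our gonality bound is a variant of Ogg's argument with supersingular points \cite{Ogg}. The count of these points by the adjunction formula is due to Ihara \cite{Ihara}.

\begin{proposition}\label{gonality}
Every component $X$ of $M_U$ satisfies $\gon\overline X\geq\kappa/(5q)$.
\end{proposition}
\begin{proof}
Suppose first that $U$ is small, so that $\kappa=2g-2$. Let $X'$ be the component to which $T$ sends $X$. The part $C$ of the cycle $T$ that lies on $X\times X'$ is the push-forward of a smooth curve $Y$ that is \'etale over both factors and has degree $q+1$ over $X$. By Theorem~\ref{carayol}, $C$ specializes to $C_1+C_2$. Here $C_1$ is the graph of $\Phi\colon\overline X\to\overline X{}'$, and $C_2$ is the transposed graph of $S^{-1}\Phi\colon\overline X{}'\to\overline X$. This sum is reduced, so $C$ is reduced and $Y$ is its normalization.

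We have $\deg K_Y=(q+1)\kappa$ and $C\cdot K_{X\times X'}=2\deg K_Y$. The adjunction formula gives $C^2+C\cdot K_{X\times X'}\geq\deg K_Y$, so $C^2\geq-(q+1)\kappa$. On the other hand $C_1^2=C_2^2=-q\kappa$. Intersection numbers are preserved by specialization, and therefore
$$C_1\cdot C_2=\tfrac12\bigl(C^2-C_1^2-C_2^2\bigr)\geq\tfrac12(q-1)\kappa .$$
The curves $C_1$ and $C_2$ meet transversally because $d\Phi=0$. Their common points correspond to the fixed points of $\psi=S^{-1}\Phi^2\colon\overline X\to\overline X$. So $\psi$ has at least $(q-1)\kappa/2$ fixed points.

Let $f\colon\overline X\to\PP^1$ have degree $\gamma\geq1$. Then $f\circ\psi$ has degree $q^2\gamma$, so it differs from $f$, and the two maps agree at no more than $(q^2+1)\gamma$ points. They agree at the fixed points of $\psi$. Hence
$$\gamma\geq\frac{(q-1)\kappa}{2(q^2+1)}\geq\frac{\kappa}{5q},$$
the last inequality being equivalent to $(3q+1)(q-2)\geq0$.

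For general $U$, choose a component $X_1$ of $M_{U'}$ above $X$, of degree $\delta$ over it. Its Hodge class has degree $\delta\kappa$. The map $\mathcal M_{U'}\to\mathcal M_U$ is a finite surjection of regular surfaces and so is flat. Thus $\overline X_1\to\overline X$ also has degree $\delta$, and $\delta\gon\overline X\geq\gon\overline X_1\geq\delta\kappa/(5q)$.
\end{proof}

Define an operator on divisors with coefficients in $\Q_\ell$ by
$$A=\varphi^2-T\varphi+qS .$$
By \eqref{congruence}, every point $P$ satisfies
\begin{equation}\label{reduction}
\overline{AP}=(\Phi^2\overline P)-\bigl((\Phi^2\overline P)+q(S\overline P)\bigr)+q(S\overline P)=0 .
\end{equation}
The following is an analogue of \cite[Proposition 2.4]{DKSS} and \cite[Proposition 2.2]{DS}, and we use the same idea of moving outwards in the Hecke graph.

\begin{proposition}\label{kernel}
The operator $A$ is injective on divisors with coefficients in $\Q_\ell$.
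\end{proposition}
\begin{proof}
The map $\rho_*$ is an isomorphism from the $G$-invariant divisors on $M_{U'}$ to the divisors on $M_U$, and it commutes with $A$. So we may assume that $U$ is small.

Suppose that $D\neq0$ and $AD=0$. Then $TD=(\varphi+qS\varphi^{-1})D$. Since all these operators commute, $T^nD=(\varphi+qS\varphi^{-1})^nD$ for all $n\geq0$. The group generated by $\varphi$ and $S$ has finite orbits on $M_U(\Fqbar)$. So there is a finite set $\Sigma$ containing the supports of all the $T^nD$.

Choose $[z,b]$ in the support of $D$, and consider the map
$$\theta\colon\mathcal L=\GL_2(F_\fq)/\GL_2(\OO_\fq)\longrightarrow M_U(\C),\qquad h\longmapsto[z,bh].$$
The set $\mathcal L$ maps onto the vertices of the Bruhat--Tits tree, which is $(q+1)$-regular. Let $f_n(h)$ be the coefficient of $\theta(h)$ in $T^nD$. Because $T$ is \'etale,
\begin{equation}\label{recursion}
f_{n+1}(h)=\sum_{j=0}^q f_n(h\beta_j),
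\end{equation}
where the $\beta_j$ represent the cosets in the inverse of the double coset defining $T$. Exactly one of the elements $h\beta_j$ lies above each neighbour of the vertex of $h$.

The stabilizer of $z$ in $B^\times$ is either $F^\times$ or the multiplicative group of a quadratic extension of $F$. Let $Z\subset\GL_2(F_\fq)$ be its image under $\gamma\mapsto b_\fq^{-1}\gamma b_\fq$. Each fibre of $\theta$ lies in a single $Z$-orbit. As $Z$ is contained in a torus, it preserves a subtree $\Lambda$ that is a vertex, an edge or a line. The distance to $\Lambda$ is therefore constant on the fibres of $\theta$, and so it is bounded on $\theta^{-1}(\Sigma)$.

Suppose $f_n\neq0$. Choose $h$ in its support such that the vertex $x$ of $h$ has the largest possible distance $r$ from $\Lambda$. Since $q+1\geq3$, there is a neighbour $x'$ of $x$ at distance $r+1$. All neighbours of $x'$ other than $x$ are at distance $r+2$. Choose $h'\in\mathcal L$ above $x'$ such that $h$ is one of the $h'\beta_j$. Then \eqref{recursion} gives $f_{n+1}(h')=f_n(h)\neq0$. As $f_0\neq0$, induction shows that the supports of the $f_n$ contain elements arbitrarily far from $\Lambda$. They all lie in $\theta^{-1}(\Sigma)$, which is a contradiction.
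\end{proof}

\section{The independence theorem}\label{sec:proof}
We first show that a non-zero divisor with zero reduction and small support has non-zero logarithm. This uses nothing about $M_U$ except its good reduction.

\subsection{Divisors with zero reduction}

\begin{lemma}\label{powersums}
Let $E\geq1$, and let $t_1,\dots,t_n\in\Fqbar$ be distinct with $v(t_j)\geq1/E$. Let $c_1,\dots,c_n\in\Q_\ell$ have sum zero and not all be zero. Put
$$\sigma_m=\frac1m\sum_{j=1}^nc_jt_j^m\qquad(m\geq1).$$
Then the $\sigma_m$ tend to zero and are not all zero. Every $m$ at which $v(\sigma_m)$ is minimal satisfies
$$m\leq 2n+2E\log_2(2E).$$
\end{lemma}
\begin{proof}
Put $s_m=\sum_jc_jt_j^m$, so that $s_0=0$. The Vandermonde determinant of the $t_j$ is non-zero, so
$$w=\min_{1\leq m\leq n-1}v(s_m)$$
is finite. Write
$$\sum_{m\geq0}s_mu^m=\sum_{j=1}^n\frac{c_j}{1-t_ju}=\frac{H(u)}{Q(u)},\qquad Q(u)=\prod_{j=1}^n(1-t_ju),$$
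where $H$ is a polynomial of degree at most $n-1$. The coefficients of $H$ are combinations of $s_0,\dots,s_{n-1}$ with coefficients of non-negative valuation, so they have valuation at least $w$. The coefficient of $u^i$ in $1/Q(u)$ has valuation at least $i/E$. Hence
$$v(\sigma_m)\geq w+\frac{m-n+1}{E}-\log_2m\qquad\text{for all }m\geq1 .$$
In particular $\sigma_m\to0$. The minimum of $v(\sigma_m)$ is at most $w$, since $v(\sigma_m)\leq v(s_m)$. So any $m$ attaining it satisfies $m\leq n+E\log_2m$. By concavity of the logarithm,
$$E\log_2m\leq E\log_2(4E)+\frac{m-4E}{4\ln2}\leq E\log_2(2E)+\frac m2 ,$$
and the claim follows.
\end{proof}

\begin{proposition}\label{tiny}
Let $D\neq0$ be a divisor with coefficients in $\Q_\ell$ on a component $X$, and suppose that $\overline D=0$. For each $y\in\overline X$ whose residue disc meets the support of $D$, let $n_y$ be the number of points of the support in that disc, and let $E_y$ be the largest value of $e(P)$ among them. If
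\begin{equation}\label{criterion}
\sum_y\bigl(2n_y+2E_y\log_2(2E_y)\bigr)<\gon\overline X,
\end{equation}
then $\int_D\omega\neq0$ for some regular differential $\omega$ on $X$.
\end{proposition}
\begin{proof}
Choose a finite unramified extension $L/F_\fq$ such that $X$ is defined over $L$ and the points $y$ are rational over its residue field. Let $\mathcal X/\OO_L$ be the corresponding component of $\mathcal M_U\otimes\OO_L$. For each $y$, write the completed local ring of $\mathcal X$ at $y$ as $\OO_L[[t_y]]$. The function $t_y$ is injective on the residue disc of $y$. Its value at a point $P$ lies in the maximal ideal of $L(P)$, a field with ramification index $e(P)$ over $\Q_\ell$. So $v(t_y(P))\geq1/e(P)$.

Write $D=\sum c_PP$ and put
$$\sigma_{y,m}=\frac1m\sum_{\overline P=y}c_P\,t_y(P)^m .$$
Let $\omega\in H^0(\mathcal X,\Omega^1_{\mathcal X/\OO_L})$ have expansions $\sum_{m\geq1}a_{y,m}t_y^{m-1}dt_y$, with $a_{y,m}\in\OO_L$. Since $D$ has degree zero on each disc,
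\begin{equation}\label{integral}
\int_D\omega=\sum_y\sum_{m\geq1}a_{y,m}\sigma_{y,m}.
\end{equation}

By Lemma~\ref{powersums}, the valuations $v(\sigma_{y,m})$ have a finite minimum $w_0$. Let it be attained at $(y_0,m_0)$. For each $y$, let $M_y$ be the largest $m$ with $v(\sigma_{y,m})=w_0$, or $0$ if there is no such $m$. The lemma gives $M_y\leq2n_y+2E_y\log_2(2E_y)$. By \eqref{criterion}, the effective divisor $W=\sum_yM_y\,y$ has degree less than $\gon\overline X$, so $h^0(\overline X,W)=1$. By the Riemann--Roch theorem, the restriction map
$$H^0(\overline X,\Omega^1)\longrightarrow H^0\bigl(\overline X,\Omega^1/\Omega^1(-W)\bigr)$$
is surjective. The same then holds over the residue field of $L$.

Regular differentials lift from the special fibre to $\mathcal X$. We can therefore choose $\omega$ such that $a_{y_0,m_0}$ is a unit, while $v(a_{y,m})>0$ for all other pairs $(y,m)$ with $m\leq M_y$. For this $\omega$, exactly one term of the convergent series \eqref{integral} has valuation $w_0$, and all the others have larger valuation. So the sum is not zero.
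\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{main}]
It is enough to prove the assertion about logarithms. Suppose that $R=\sum c_iP_i$ is a non-zero divisor with $c_i\in\Q_\ell$ and $\log\iota(R)=0$. By \eqref{equivariance} and Section~\ref{sec:log}, also $\log\iota(AR)=0$. By \eqref{reduction}, $AR$ has zero reduction. In particular it has degree zero on each component, so $\iota(AR)=[AR]$. By Proposition~\ref{kernel}, its restriction $D$ to some component $X$ is not zero. Thus
$$D\neq0,\qquad\overline D=0,\qquad\int_D\omega=0\ \text{ for every regular differential $\omega$ on $X$}.$$
Let $\Theta$ be the left-hand side of \eqref{criterion} for this $D$. We will show that $\Theta<\kappa/(5q)$, which contradicts Propositions~\ref{gonality} and~\ref{tiny}.

Let $\Sigma_i$ consist of $\varphi^2P_i$, $SP_i$ and the points of $T\varphi P_i$. The support of $D$ lies in $\Sigma=\bigcup_i\Sigma_i$, and
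$$\#\Sigma\leq(q+3)k\leq\tfrac52qk .$$

Assume a). The divisor $T\varphi P_i$ is effective of degree $q+1$ and rational over $F_\fq(\varphi P_i)$. So every $P\in\Sigma_i$ satisfies $e(P)\leq(q+1)e_i\leq\frac32qe_i$. By \eqref{congruence}, $\Sigma_i$ meets only the residue discs of $\Phi^2\overline P_i$ and $S\overline P_i$. Hence
$$\Theta\leq5qk+6q\sum_{i=1}^ke_i\log_2(3qe_i)<8q\sum_{i=1}^ke_i\log_2(3qe_i)\leq\frac{\kappa}{5q},$$
where the strict inequality holds because $\log_2(3qe_i)\geq\log_26>\frac52$.

Assume b). Then $\Sigma$ is stable under $\Gal(\Fqbar/F_\fq)$. The orbit of a point $P\in\Sigma$ under the inertia group has $e(P)/e_0$ elements, and it lies in the residue disc of $P$. So $E_y$ is at most $e_0$ times the number of points of $\Sigma$ in the disc of $y$. It follows that $\sum_yE_y\leq\frac52qe_0k$, and therefore
$$\Theta\leq5qk+5qe_0k\log_2(5qe_0k)<8qe_0k\log_2(5qe_0k)\leq\frac{\kappa}{5q}.$$
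This gives the contradiction in both cases.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{eichler}]
Let $\mathfrak D$ be the discriminant of $B$ and $\mathfrak M$ the level of $\OO$. Each component of $M_U(\C)$ is the quotient of $\HH$ by the units of totally positive reduced norm in an Eichler order of level $\mathfrak M$. Modulo scalars, the units of norm $1$ have index at most $2^{[F:\Q]}$ in this group. The volume formula \cite[Chapter 39]{Voight} therefore gives
$$\kappa\gg_F\prod_{\mathfrak p\mid\mathfrak D}(\mathrm N\mathfrak p-1)\prod_{\mathfrak p^r\parallel\mathfrak M}\mathrm N\mathfrak p^{\,r-1}(\mathrm N\mathfrak p+1)\gg_{F,\varepsilon}N^{1-\varepsilon/2}.$$
There is a rational prime $\ell\ll\log(2N)$ that does not divide $N$. Any prime $\fq$ above it is good, and has $q\leq\ell^{[F:\Q]}$ and $e_0\leq[F:\Q]$. So condition b) of Theorem~\ref{main} holds for $k\leq N^{1-\varepsilon}$ once $N$ is large.
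\end{proof}

\begin{remark}\label{sharp}
On a component $X$ of genus $g\geq1$ there is always a non-trivial relation among at most $2g+2$ algebraic points with $e(P)=e_0$. To see this, choose such points $Q_1,\dots,Q_g$ so that the map $\overline X{}^g\to\Pic^g(\overline X)$ is \'etale at their reduction. Choose two more such points $P\neq P'$ in one residue disc that contains none of the $Q_i$. By Hensel's lemma there are points $Q_i'$, with $\overline{Q_i'}=\overline{Q_i}$ and $e(Q_i')=e_0$, such that
$$\sum_{i=1}^g(Q_i'-Q_i)\sim P-P' .$$
They are algebraic over $F$, because they form an isolated solution of this relation. So for fixed $q$, condition a) is optimal for unramified points up to a constant factor.
\end{remark}

\section{CM points}\label{sec:CM}
Let $K\subset B$ be a totally imaginary quadratic extension of $F$, and let $z\in\HH$ be the fixed point of $K^\times$. The points $P=[z,b]$ are the points with \emph{CM by $K$}. By Shimura's reciprocity law, they are defined over $K^{\mathrm{ab}}$, and the Artin symbol of $t\in\widehat K^\times$ sends $P$ to $[z,t^{\pm1}b]$. The sign depends on the normalization of the Artin map. We say that $P$ has \emph{conductor prime to $\fq$} if
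$$(K\otimes_FF_\fq)\cap b_\fq\,\mathrm{Mat}_2(\OO_\fq)\,b_\fq^{-1}=\OO_K\otimes_{\OO_F}\OO_\fq .$$

\begin{corollary}\label{cm}
Let $P_1,\dots,P_k$ be distinct CM points of $M_U$ with conductors prime to the good prime $\fq$. If
$$k\leq\frac{\kappa}{80\,q^2e_0\log_2(6qe_0)},$$
then $\iota(P_1),\dots,\iota(P_k)$ are linearly independent over $\Q$, and their logarithms at any place above $\fq$ are linearly independent over $\Q_\ell$.
\end{corollary}
\begin{proof}
Let $K_i$ be the CM field of $P_i$. By hypothesis, $(\OO_{K_i}\otimes_{\OO_F}\OO_\fq)^\times$ fixes $P_i$, so $K_i(P_i)/K_i$ is unramified above $\fq$. Hence $e_i\leq2e_0$, and condition a) of Theorem~\ref{main} holds.
\end{proof}

The CM fields in Corollary~\ref{cm} may be equal or different. There is no upper or lower bound on their discriminants.

\begin{example}
Let $F=\Q$ and $M_U=X_0^D(M)$, with $D>1$ and $DM$ odd. Then
$$\kappa=\frac16\prod_{p\mid D}(p-1)\prod_{p^r\parallel M}p^{r-1}(p+1),$$
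and we can take $\fq=2$. Any set of at most $\kappa/414$ points defined over fields unramified at $2$ is linearly independent in the Jacobian. So is any set of at most $\kappa/1148$ CM points of odd conductor.
\end{example}

Applying Theorem~\ref{main} to a single Galois orbit gives non-vanishing for each character separately. Here the conductor is unrestricted.

\begin{corollary}\label{derivative}
Let $P\in M_U(\Fbar)$ have CM by $K$, and put $h=[K(P):K]$. Suppose that for some good prime $\fq$
$$he_0\log_2(10qe_0h)\leq\frac{\kappa}{80q^2}.$$
Then for every character $\chi$ of $\Gal(K(P)/K)$ there is a cuspidal automorphic representation $\pi$ of parallel weight $2$, occurring in $J_U$, such that $L(s,\pi,\chi)$ has a simple zero at the centre. In the setting of Corollary~\ref{eichler}, this holds whenever $h\leq N^{1-\varepsilon}$ and $N$ is large enough in terms of $F$ and $\varepsilon$.
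\end{corollary}
\begin{proof}
The $\Gal(\Fbar/F)$-orbit of $P$ has at most $2h$ elements, so it satisfies condition b) of Theorem~\ref{main}. Hence the $h$ elements $\iota(\sigma P)$, for $\sigma\in\Gal(K(P)/K)$, are linearly independent over $\Q$. They remain independent over $\C$ in $J_U(\Fbar)\otimes\C$. In particular $\sum_\sigma\chi(\sigma)\iota(\sigma P)\neq0$, and Theorem~\ref{yzz} applies. The last assertion follows from the estimates for $\kappa$ and $q$ in the proof of Corollary~\ref{eichler}.
\end{proof}

\end{document}
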